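\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\vac}{|0\rangle}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Cone}{\operatorname{Cone}}

\title{Shift of argument subalgebras for affine Lie algebras\\ and their Gelfand-Tsetlin degeneration}
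\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The affine counterpart of a classical shift of argument subalgebra is the family of local Hamiltonians of the generalized AKNS hierarchy attached to a Cartan element $\mu$ of a simple Lie algebra $\g$. Feigin and Frenkel conjectured in 1999 that these Hamiltonians can be quantized. We prove this for every simple $\g$ and every nonzero $\mu$, regular or not. For regular $\mu$ we obtain $\operatorname{rk}\g$ commuting local Hamiltonians of each spin in the affine vertex algebra of any level. At generic level their images in $U(\g)$, together with the Cartan subalgebra, generate the quantum shift of argument subalgebra. We also compute the Gelfand-Tsetlin limit of these families. In types B and C it consists of one Hamiltonian of each spin in each of the successive coset algebras.
\end{abstract}

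\tableofcontents

\section{Introduction}

\subsection{Shift of argument subalgebras.}

Let $\g$ be a complex simple Lie algebra with a Cartan subalgebra $\h$ and a nondegenerate invariant form $(\cdot,\cdot)$. Given $\mu\in\h$, expand the functions $\Phi(x+\zeta\mu)$, for $\Phi\in S(\g)^\g$, in powers of $\zeta$. The coefficients generate a Poisson-commutative subalgebra $A_\mu\subset S(\g)$ \cite{MF}. Vinberg \cite{V} asked whether it lifts to a commutative subalgebra $\mathcal A_\mu\subset U(\g)$. For regular $\mu$ a lift was constructed in \cite{R2,FFT} from the center of the affine vertex algebra at the critical level.

When $\mu$ degenerates along a chain of Levi subalgebras, one obtains the Gelfand-Tsetlin subalgebra in type A \cite{V,Sh}. Rybnikov and Zavalin \cite{RZ} computed the analogous limit for $\g_r=\mathfrak{sp}_{2r}$ and $\g_r=\mathfrak o_{2r+1}$. It is assembled from images of Bethe subalgebras of twisted Yangians in the centralizers $U(\g_m)^{\g_{m-1}}$.

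This paper carries both the quantization and the degeneration over to the affine Lie algebra $\widehat\g$. The construction of \cite{R2,FFT} would then require a critical level center for a double loop algebra, and none is known. We use a different method.

\subsection{Classical Hamiltonians in the affine case.}

Fix $0\ne\mu\in\h$. Let $\fl$ be its centralizer, let $\fz$ be the center of $\fl$, and put $\fm=[\mu,\g]$, so that $\g=\fl\oplus\fm$. Let $P$ be the algebra of differential polynomials in a $\g$-valued function $J$. It is graded by weight, with $\partial^rJ$ of weight $r+1$. The space of local functionals $P/\partial P$ carries the Kac-Moody Poisson bracket. We write $\int p$ for the class of $p$.

The affine version of the shifted argument is the operator $\cL=\partial+J+\zeta\mu$. There is a unique series $u=\sum_{n\ge1}u_n\zeta^{-n}$ with $u_n\in P\otimes\fm$ such that
\begin{equation}\label{eq:dress}
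e^{-\ad u}\cL=\partial+\zeta\mu+\sum_{n\ge0}h_n\zeta^{-n},\qquad h_n\in P\otimes\fl .
\end{equation}
The coefficient $h_n$ has weight $n+1$. The functionals
$$I_{n,\gamma}=\int(\gamma,h_n),\qquad n\ge1,\quad\gamma\in\fz,$$
Poisson commute. They are the Hamiltonians of the generalized AKNS hierarchy, and $n$ is called the \emph{spin}; see \cite{DS,FF2}. For constant $J$, formula \eqref{eq:dress} expresses the generators of $A_\mu$ through the $h_n$.

Feigin and Frenkel conjectured that all these Hamiltonians can be quantized \cite{FF2}. In \cite{FF3} they placed the problem in the setting of affine Gaudin models, as the affine form of the quantization of $A_\mu$.

\subsection{Quantization.}

Let the level $k$ be an indeterminate and put $\KK=\CC(k)$. For a finite-dimensional $\g$-module $E$, let $\VV(E)$ be the Weyl module of level $k$ over $\KK$, and let $T=L_{-1}$ be the Sugawara translation operator. The vacuum module $V=\VV(\CC)$ is a vertex algebra. The space $V/TV$ of quantum local functionals is a Lie algebra under $[\int a,\int b]=\int a_{(0)}b$. Taking zero modes on the circle represents it by degree-preserving operators on positive energy $\widehat\g$-modules \cite{Zh}. After the currents are divided by $k$, the limit of $V/TV$ as $k\to\infty$ is $P/\partial P$; see Section~\ref{ss:limit}.

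For $y\in\g$, let $v_y$ be the corresponding vector of degree $0$ in $\VV(\g)$. For $n\ge1$ define
\begin{equation}\label{eq:def}
\cI_n(\mu)=\Big\{\textstyle\int a\ :\ a\in V^{\fl[t]}\text{ has degree }n+1,\quad a_{(0)}v_\mu\in T\,\VV(\g)\Big\}\subset V/TV .
\end{equation}
Our main result proves the conjecture of Feigin and Frenkel.

\medskip
\noindent\textbf{Theorem A.} \textit{Let $\g$ be any simple Lie algebra and let $0\neq\mu\in\h$.
\begin{enumerate}
\item[(i)] For every $n\ge1$ we have $\dim\cI_n(\mu)=\dim\fz$. For each $\gamma\in\fz$, some element of $\cI_n(\mu)$ has classical limit $I_{n,\gamma}$.
\item[(ii)] The Hamiltonians in $\bigoplus_n\cI_n(\mu)$ commute with each other and with $\widehat\fl$.
\item[(iii)] The spaces $\cI_n(\mu)$ specialize to every complex level $k$. The specializations have the same dimension and still commute.
\end{enumerate}}
\medskip

For regular $\mu$ the Hamiltonians of spin $1$ are the familiar ones. Choose root vectors with $(e_\alpha,f_\alpha)=1$, put $h_\alpha=[e_\alpha,f_\alpha]$, and write $x[n]=x\otimes t^n$. Then $\cI_1(\mu)$ is spanned by the classes of
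\begin{equation}\label{eq:quadratic}
H_\gamma=\sum_{\alpha>0}\frac{\alpha(\gamma)}{\alpha(\mu)}\Big(e_\alpha[-1]f_\alpha[-1]+f_\alpha[-1]e_\alpha[-1]-\frac1k\,h_\alpha[-1]^2\Big)\vac,\qquad\gamma\in\h .
\end{equation}
The whole family is an affine lift of $\mathcal A_\mu$. Indeed, its action in degree $0$ gives elements of $U(\g)\otimes\KK$ which, together with $\h$, generate $\mathcal A_\mu\otimes\KK$ (Corollary~\ref{cor:finite}).

\begin{rem}
The condition in \eqref{eq:def} is Zamolodchikov's criterion \cite{Za} for a charge to be conserved, to first order, when the coset theory $V^{\fl[t]}$ is perturbed by the field $v_\mu$. For regular $\mu$ these perturbations are the homogeneous sine-Gordon models \cite{FGHM}. Theorem~A supplies them with conserved charges of every spin.
\end{rem}

\subsection{The Gelfand-Tsetlin limit.}

Let $0\ne\mu_0\in\h$ have centralizer $\fl_0=\fz_0\oplus\g'$, where $\fz_0$ is the center and $\g'$ is simple. The vertex algebra $V'$ of $\g'$ is a subalgebra of $V$. For $0\ne\mu_1\in\h\cap\g'$, let $\cI'_n(\mu_1)$ be the space \eqref{eq:def} for $\g'$.

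\medskip
\noindent\textbf{Theorem B.} \textit{For every $n\ge1$ we have, in the Grassmannian,
$$\lim_{\varepsilon\to0}\cI_n(\mu_0+\varepsilon\mu_1)=\cI_n(\mu_0)\oplus\cI'_n(\mu_1).$$}

Take $\g_r=\mathfrak{sp}_{2r}$ or $\mathfrak o_{2r+1}$, with the standard Cartan generators $F_{11},\dots,F_{rr}$ as in \cite{RZ}. Put
$$\mu=F_{rr}+\varepsilon_1\big(F_{r-1,r-1}+\varepsilon_2(F_{r-2,r-2}+\cdots)\big)$$
and let $\varepsilon_1,\varepsilon_2,\dots$ tend to zero in this order. By Theorem~B the limit of $\cI_n(\mu)$ is a sum of $r$ lines. The $m$-th line is the space $\cI_n(F_{mm})$ for $\g_m$, and its densities commute with $\widehat\g_{m-1}$. This is the affine analogue of \cite[Theorem~A]{RZ}, with coset vertex algebras in place of centralizers.

\subsection{Earlier work and the method.}

Much is known for $\mathfrak{sl}_2$, through the integrable perturbations of parafermion theories \cite{Fa,FL}. In type A, quantum toroidal algebras provide $q$-deformed commuting families \cite{FJM}. For general $\g$ we know of constructions in low spin only: the quadratic Hamiltonians \cite{FF3} and the charges of spin $1$ and $2$ in \cite{FGHM}.

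Our overall strategy is that of Feigin and Frenkel \cite{FF1}, who quantized the integrals of affine Toda theories. One realizes the Hamiltonians as cohomology classes of a complex of screening operators and shows, by a parity argument, that they survive deformation. The relation between the classical AKNS hierarchy and Lie algebra cohomology is also theirs \cite{FF2}. For AKNS there are Hamiltonians of every spin, so the parity of the spin alone does not separate them from the obstructions.

We add two ingredients. The first is a three-term complex of Weyl modules, which replaces the complex of Wakimoto modules. Its differential is a residue of a vertex operator which is single-valued and anticommutes with itself. The second is the Chevalley involution, which acts on this complex. It has opposite signs on the classical Hamiltonians and on the obstructions to quantizing them. The same sign also forces the quantum Hamiltonians to commute.

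\subsection{Plan of the paper.}

Section~2 constructs the screening complex, and Section~3 computes the cohomology of its classical limit. Section~4 proves Theorem~A, except for the existence statement for $\mathfrak{sl}_2$. Section~5 proves Theorem~B, deduces this remaining case, and lists some open questions.

\section{Weyl modules and screening operators.}

\subsection{Weyl modules.}

The relations of $\widehat\g$ are $[x[m],y[n]]=[x,y][m+n]+mk(x,y)\delta_{m+n,0}$. We grade $\VV(E)=U(t^{-1}\g[t^{-1}])\otimes E\otimes\KK$ by degree, with $E$ in degree $0$. Let $\xi^a,\xi_a$ be dual bases of $\g$; repeated indices are summed. Let $2h^\vee$ be the eigenvalue of $\xi^a\xi_a$ on $\g$, and put $\hbar=(k+h^\vee)^{-1}$. The operator $T$ is determined by
\begin{equation}\label{eq:T}
[T,x[n]]=-n\,x[n-1],\qquad Tv=\hbar\,\xi^a[-1]\,\xi_av\quad(v\in E).
\end{equation}

Let $\fs\subset\g$ be a Levi subalgebra or the derived algebra of one. With the restricted form, it has its own Weyl modules and Sugawara operators. A vector is called \emph{$\fs$-singular} if it is killed by $t\fs[t]$. The following fact is standard.

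\begin{lemma}\label{le:ss}
As an $\widehat\fs$-module, $\VV(E)$ is a direct sum of irreducible Weyl modules, and it is freely generated over $U(t^{-1}\fs[t^{-1}])$ by its $\fs$-singular vectors. For $\fs=\g$, the singular vectors are those of degree $0$.
\end{lemma}

\begin{proof}
The difference between the Sugawara operator $L_0$ of $\fs$ and the degree operator commutes with $\widehat\fs$. On a singular vector of degree $n$ lying in an irreducible $\fs$-module, it acts by a scalar $-n+O(\hbar)$. Hence, within one generalized eigenspace, the singular vectors of all graded subquotients have the same degree. The same holds for a Weyl module of $\widehat\fs$. The map from the Weyl module on the lowest component of the eigenspace therefore has zero kernel and zero cokernel.
\end{proof}

\subsection{The classical limit.}\label{ss:limit}

Let $R=\CC[\hbar]_{(\hbar)}$ be the local ring at $k=\infty$. Let $\VV_R(E)$ be the $R$-span of the vectors $\hbar^rx_1[-n_1]\cdots x_r[-n_r]v$ with $n_i\ge1$ and $v\in E$. This lattice is stable under $T$ and under $\g[t]$. We have
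$$\VV_R(E)/\hbar=P\otimes E,$$
where $\hbar x[-r-1]$ becomes multiplication by $(x,\partial^rJ)/r!$. \emph{Classical limit} will always mean reduction modulo $\hbar$ in these lattices. By \eqref{eq:T}, the operator $T$ reduces to
\begin{equation}\label{eq:partial}
\partial(p\otimes v)=\partial p\otimes v+p\,(\xi^a,J)\otimes\xi_av .
\end{equation}
Regard $P\otimes E$ as the space of $E$-valued polynomial functions of a formal connection $\partial_s+J(s)$. Then $x[n]$, for $n\ge1$, reduces to the infinitesimal gauge transformation with parameter $xs^n$.

Let $\bar P$ be the quotient of $P$ obtained by requiring $J$ to take values in $\fm$. Formula \eqref{eq:partial} also defines $\partial$ on $\bar P\otimes E$.

\begin{lemma}\label{le:inj}
The kernel of $\partial$ on $P\otimes E$, and on $\bar P\otimes E$, is $E^\g$. The kernel of $T$ on $\VV(E)$ is $E^\g\otimes\KK$. If $Tb$ is $\fl[t]$-invariant, then so is $b$.
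\end{lemma}

\begin{proof}
If $\partial^rJ$ is the highest derivative occurring in $f$, then $\partial^{r+1}J$ occurs in $\partial f$. So the kernel of $\partial$ lies in $E$, where it equals $E^\g$ or $E^\fm$. These agree, since $\fm$ generates $\g$. The statement about $\ker T$ follows by reduction modulo $\hbar$.

If $Tb$ is invariant, then $Tx[n]b+n\,x[n-1]b=0$ for all $x\in\fl$ and $n\ge0$. By induction on $n$, the vector $x[n]b$ lies in $\ker T\cap\operatorname{im}T$, which is zero.
\end{proof}

\begin{lemma}\label{le:gauge}
The restriction map $(P\otimes E)^{t\fl[t]}\to\bar P\otimes E$ is injective. It induces an isomorphism of $\fl$-modules $\VV_R(E)^{t\fl[t]}/\hbar\to\bar P\otimes E$.
\end{lemma}

\begin{proof}
A gauge transformation from $\exp(s\fl[[s]])$ makes any $J(s)$ take values in $\fm$. This proves the injectivity. The submodule $\VV_R(E)^{t\fl[t]}$ is saturated, so its reduction embeds in $\bar P\otimes E$. By Lemma~\ref{le:ss} and the PBW theorem, the two have the same dimension in each degree.
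\end{proof}

\subsection{Single-valued vertex operators.}

Let $m:\g\otimes E\to E'$ be a homomorphism of $\g$-modules. Since the level is generic, there is a family of series $\psi_y(z)=\sum_{n\in\mathbb Z}\psi_{y,n}z^n$, linear in $y\in\g$, with $\psi_{y,n}:\VV(E)\to\VV(E')$ of degree $n$, such that
\begin{equation}\label{eq:vo}
[x[n],\psi_y(z)]=z^n\psi_{[x,y]}(z)
\end{equation}
and $\psi_{y,0}v=m(y\otimes v)$ for $v\in E$. This is the standard existence theorem for vertex operators; see \cite{TK} and \cite[Lecture~3]{EFK}.

We will use the following \emph{uniqueness principle}: a family satisfying \eqref{eq:vo} vanishes if its leading component $E\to E'$ vanishes. Indeed, moving negative modes to the left shows that the degree $0$ component of $\psi_y(z)b$ is zero for all $y$ and $b$. If all components of degree less than $r$ are zero, then by \eqref{eq:vo} those of degree $r$ are singular. They vanish by Lemma~\ref{le:ss}. The same argument applies to families in two variables which commute with $x[n]$ as $\psi_y(z)\psi_{y'}(w)$ does.

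Let $\Omega=\xi^a\otimes\xi_a$, acting on $\g\otimes E$.

\begin{prop}\label{pr:vo}
Suppose that $m\circ\Omega=0$. Then $[T,\psi_y(z)]=\partial_z\psi_y(z)$, and all $\psi_{y,n}$ preserve the lattices. Modulo $\hbar$ the operator $\psi_y(z)$ is $P$-linear, and $\psi_y(z)v=m(e^{z\partial}y\otimes v)$ for $v\in E$.
\end{prop}

\begin{proof}
By \eqref{eq:T}, the family $[T,\psi_y(z)]-\partial_z\psi_y(z)$ satisfies \eqref{eq:vo}. For $v\in E$ we have
$$\psi_y(z)Tv=\hbar\,\xi^a[-1]\psi_y(z)\xi_av-\hbar z^{-1}\psi_{[\xi^a,y]}(z)\xi_av .$$
So the leading component of this family is $\hbar z^{-1}m\Omega(y\otimes v)=0$, and the family vanishes.

Put $\phi_n(y\otimes v)=\psi_{y,n}v$. The identity just proved gives
$$\phi_n\circ(n-\hbar\Omega)=T\phi_{n-1}-\hbar\,\xi^a[-1]\,\phi_{n-1}\circ(1\otimes\xi_a),\qquad n\ge1 .$$
The operator $n-\hbar\Omega$ is invertible over $R$, so every $\phi_n$ takes values in $\VV_R(E')$. Modulo $\hbar$ this recursion is solved by $\phi_n(y\otimes v)=m(\partial^ny\otimes v)/n!$. Finally,
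\begin{equation}\label{eq:move}
\psi_y(z)\,\hbar x[-n]=\hbar x[-n]\,\psi_y(z)+\hbar z^{-n}\psi_{[y,x]}(z).
\end{equation}
This extends the integrality from $E$ to $\VV_R(E)$ and proves $P$-linearity modulo $\hbar$.
\end{proof}

\subsection{The screening complex.}

Let $\eta$ be an odd $\g$-valued variable. Let $A=A^0\oplus A^1\oplus A^2$ be the exterior algebra on its components, modulo the components of $[\eta,\eta]$ and all products of three generators. We identify $A^1$ with $\g$ by $y\mapsto(y,\eta)$. Thus $A^2=\Lambda^2\g/\g$. By \eqref{eq:partial}, the derivation $\partial$ of $P\otimes A$ satisfies $\partial\eta=-[J,\eta]$.

The multiplication maps $\g\otimes A^j\to A^{j+1}$ satisfy the hypothesis of Proposition~\ref{pr:vo}. For $j=0$ this is trivial. For $j=1$ it follows from the Jacobi identity:
$$([\xi^a,y],\eta)\,([\xi_a,y'],\eta)=([y,\eta],[y',\eta])=\tfrac12\,([y,y'],[\eta,\eta])=0 .$$
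We therefore have vertex operators $\psi_y(z):\VV(A^j)\to\VV(A^{j+1})((z))$. Put
$$Q=\hbar^{-1}\Res_z\psi_\mu(z).$$

Give a vector of degree $r$ in $\VV(A^j)$ the \emph{weight} $r+j$. Let $\sigma$ be a Chevalley involution of $\g$, so that $\sigma=-1$ on $\h$. It preserves $\fl$ and $\fm$ and acts on each $\VV(A^j)$. Let $\tau$ act on $\VV(A^j)$ as $(-1)^j\sigma$.

\begin{prop}\label{pr:Q}
(i) The sequence $V\xrightarrow{Q}\VV(A^1)\xrightarrow{Q}\VV(A^2)$ is a complex. The operator $Q$ preserves weights and commutes with $T$, $\widehat\fl$ and $\tau$.

(ii) The operator $Q$ preserves the lattices. Modulo $\hbar$ it is the odd derivation of $P\otimes A$ given by
$$Q\,\partial^rJ=-\partial^r[\mu,\eta],\qquad Q\eta=0 .$$

(iii) For $a\in V$ we have $\hbar\,Qa\equiv-a_{(0)}v_\mu\pmod{T\,\VV(\g)}$.
\end{prop}

\begin{proof}
(i) The operator $Q$ lowers the degree by $1$, so it preserves weights. It commutes with $T$ by Proposition~\ref{pr:vo}, and with $\widehat\fl$ by \eqref{eq:vo}. Uniqueness gives $\sigma\psi_y(z)\sigma^{-1}=\psi_{\sigma y}(z)$. Since $\sigma\mu=-\mu$, it follows that $Q$ commutes with $\tau$.

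By Proposition~\ref{pr:vo} we have $\psi_{y'}(w)\vac=e^{wT}v_{y'}$. For $n\ge1$, the degree $0$ component of $\psi_y(z)T^nv_{y'}$ is $(-\partial_z)^n$ applied to a constant, so it is zero. Hence the leading component of $\psi_y(z)\psi_{y'}(w)$ is $(y,\eta)(y',\eta)$. This is skew-symmetric in $y,y'$ and does not depend on $z,w$. By the uniqueness principle,
$$\psi_y(z)\psi_{y'}(w)+\psi_{y'}(w)\psi_y(z)=0\quad\text{on }V.$$
Setting $y=y'=\mu$ and taking both residues gives $Q^2=0$.

(ii) The operator $Q$ kills the vectors of degree $0$. By \eqref{eq:move},
$$Q\,\hbar x[-r-1]=\hbar x[-r-1]\,Q+\psi_{[\mu,x],r}.$$
By Proposition~\ref{pr:vo}, the last term preserves the lattices and reduces to left multiplication by $\partial^r([\mu,x],\eta)/r!$. Both assertions follow.

(iii) By skew-symmetry of intertwining operators \cite[\S5.4]{FHL}, the formula $a\mapsto e^{zT}Y(a,-z)v_y$ defines a family satisfying \eqref{eq:vo}. By uniqueness it equals $\psi_y(z)$. Now take the residue.
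\end{proof}

\section{Cohomology of the classical complex.}

Let $C=\bar P\otimes A$. The operators $Q$, $\partial$ and $\tau$ descend to $C$ and commute with each other. We need the cohomology in degrees $0$ and $1$ of the complex of local functionals
$$F=C^\fl/\partial C^\fl .$$
We compute it by comparing $C$ with a Chevalley-Eilenberg complex.

\subsection{Cohomology of current algebras.}

Let $\Lambda$ be the exterior algebra on the components of odd $\g$-valued variables $c_1,c_2,\dots$, where $c_n$ has weight $n$. Put $c=\sum_nc_n\zeta^{-n}$. With the differential $Qc=\frac12[c,c]$, the algebra $\Lambda$ is the graded cochain complex of $t\g[t]$.

\begin{theorem}[Garland and Lepowsky \cite{GL}]\label{th:GL}
The space $H^j(\Lambda)$ has no nonzero $\g$-invariants for $j>0$. The space $H^1(\Lambda)$ is concentrated in weight $1$. If $\g\ne\mathfrak{sl}_2$, then $H^2(\Lambda)$ is concentrated in weight $2$.
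\end{theorem}

These are consequences of the following description in \cite{GL}. The space $H^j(\Lambda)$ is a sum of irreducible modules indexed by the elements $w$ of length $j$ in the affine Weyl group which are minimal in their cosets modulo the finite Weyl group. The weight of such a summand is the coefficient of $\alpha_0$ in $\hat\rho-w\hat\rho$, and its Casimir eigenvalue is $2h^\vee$ times its weight. For $w=s_0s_i$ the weight is $1+\langle\alpha_i,\theta^\vee\rangle$, where $\theta$ is the highest root. This equals $2$ unless $\alpha_i=\theta$.

Consider the homomorphism $\Lambda\to A$ which sends $c_1$ to $\eta$ and all other $c_n$ to zero. It is a map of complexes, if $A$ is given the zero differential. It is surjective on cohomology. By Theorem~\ref{th:GL}, the map $H^j(\Lambda)\to A^j$ is bijective for $j\le1$, and also for $j=2$ when $\g\neq\mathfrak{sl}_2$.

\subsection{The full complex.}

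Put $B=\bar P\otimes\Lambda$. Extend $\partial$ and $Q$ to derivations of $B$ by
$$\partial c_n=-[J,c_n]-[\mu,c_{n+1}],\qquad Q\,\partial^rJ=-\partial^r[\mu,c_1].$$
These formulas say that
\begin{equation}\label{eq:QL}
Q\cL=-[\cL,c].
\end{equation}
Both $Q\partial c$ and $\partial Qc$ are equal to $[[\mu,c_1],c]-\frac12[J+\zeta\mu,[c,c]]$. Hence $Q$ commutes with $\partial$. Since $Q^2$ kills $J$ and $c$, it is zero.

Define an involution $\tau$ of $B$ by the substitutions $J\mapsto\sigma J$ and $c_n\mapsto(-1)^n\sigma c_n$. It commutes with $Q$ and $\partial$. The projection $B\to C$ is compatible with $Q$, $\partial$, $\tau$, the weights and the action of $\fl$.

\begin{lemma}\label{le:B}
We have $H^0(B)=\CC$. The space $H^\bullet(B^\fl)$ is the exterior algebra on the classes $(\gamma,c_n)$, where $n\ge1$ and $\gamma$ runs over a basis of $\fz$. The operator $\partial$ acts on it by zero. On the part of $H^j(B^\fl)$ of weight $w$, the involution $\tau$ acts by $(-1)^{w+j}$.
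\end{lemma}

\begin{proof}
Let $\mathfrak I\subset B$ be the ideal generated by the components of all $\partial^rJ$ and by the $\fm$-components of all $c_n$. It is stable under $Q$ and contains $\partial B$. The quotient $B/\mathfrak I$ is the cochain complex of $t\fl[t]$.

Filter $B$ by the polynomial degree in all generators. This filtration is finite in each weight. The linear part of $Q$ kills all $c_n$ and sends $\partial^rJ$ to $(-\ad\mu)^{r+1}c_{r+1}$. Since $\ad\mu$ is invertible on $\fm$, the linear part is a Koszul differential, and it is acyclic on $\mathfrak I$. So $\mathfrak I$ is acyclic. Therefore $H^\bullet(B)=H^\bullet(t\fl[t])$, and $\partial$ acts by zero on cohomology.

Apply the K\"unneth formula and Theorem~\ref{th:GL} to the simple factors of $\fl$. This shows that the $\fl$-invariant part of $H^\bullet(t\fl[t])$ is $H^\bullet(t\fz[t])$, which is the stated exterior algebra. Finally, $\sigma=-1$ on $\fz$, so $\tau$ multiplies $(\gamma,c_n)$ by $(-1)^{n+1}$.
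\end{proof}

\subsection{Local functionals.}

A subscript will denote the component of a given weight.

\begin{prop}\label{pr:classical}
Let $n\ge1$.

(i) The map $\gamma\mapsto I_{n,\gamma}$ induces an isomorphism $\fz\to H^0(F)_{n+1}$. The involution $\tau$ acts on this space by $(-1)^{n+1}$.

(ii) If $\g\ne\mathfrak{sl}_2$, then $\tau$ acts on $H^1(F)_{n+1}$ by $(-1)^n$.

(iii) The kernel of $Q:C^0\to C^1$ is $\CC$.
\end{prop}

\begin{proof}
For a complex $X$ with an endomorphism $\partial$, let $\Cone(X)$ be the cone of $\partial$. It has terms $X^j\oplus X^{j+1}$ and fits into an exact sequence
\begin{equation}\label{eq:cone}
H^j(X)\xrightarrow{\partial}H^j(X)\to H^j(\Cone(X))\to H^{j+1}(X)\xrightarrow{\partial}H^{j+1}(X).
\end{equation}
The modules $A^1$ and $A^2$ have no invariants, the latter by Theorem~\ref{th:GL}. By Lemma~\ref{le:inj}, the operator $\partial$ is then injective on $C$ in positive weights. Hence $\Cone(C^\fl)$ computes the cohomology of $F$ in weight $n+1$.

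Let $N$ be the kernel of $B\to C$. Then $N=\bar P\otimes N_0$, where $N_0$ is the kernel of $\Lambda\to A$, and $H^j(N_0)=\ker(H^j(\Lambda)\to A^j)$. These spaces have no $\g$-invariants. They vanish for $j\le d$, where $d=2$ if $\g\ne\mathfrak{sl}_2$ and $d=1$ if $\g=\mathfrak{sl}_2$.

Filter $N$ by the weight carried by the variables $c_i$. This filtration is finite in each total weight. On the associated graded, $Q$ is the differential of $N_0$, and $\partial$ is given by \eqref{eq:partial}. By Lemma~\ref{le:inj}, this $\partial$ is injective on every $\bar P\otimes H^j(N_0)$. By \eqref{eq:cone}, the cone of the associated graded has no cohomology in degrees $j\le d$. It follows that
$$H^j(N)=0,\qquad H^j(\Cone(N))=0\qquad\text{for }j\le d .$$
The first equality gives $H^0(C)=H^0(B)=\CC$, which is (iii). The second gives $H^j(\Cone(B))\cong H^j(\Cone(C))$ for $j<d$.

Take $\fl$-invariants and use \eqref{eq:cone} and Lemma~\ref{le:B}. For $j<d$ we obtain $\tau$-equivariant exact sequences
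$$0\to H^j(B^\fl)_{n+1}\to H^j(F)_{n+1}\to H^{j+1}(B^\fl)_n\to0 .$$
The involution $\tau$ acts on both outer terms by $(-1)^{n+1+j}$. This proves (ii) and the sign in (i). It also shows that $\dim H^0(F)_{n+1}=\dim\fz$.

It remains to identify the classes in (i). The densities $(\gamma,h_n)$ are $\fl$-invariant. Put $g=e^u$ and $c'=g^{-1}cg-g^{-1}Qg$. By \eqref{eq:QL} we have $Q(g^{-1}\cL g)=-[g^{-1}\cL g,c']$. Pair this with $\gamma$, which commutes with $\mu$ and with all $h_i$. We get $Q(\gamma,h_n)=-\partial(\gamma,c'_n)$, so $I_{n,\gamma}$ is a cocycle of $F$.

For $J$ with values in $\fm$, the linear part of $u$ is $-(\zeta\ad\mu+\partial)^{-1}J$. The quadratic part of $\sum h_n\zeta^{-n}$ is the $\fl$-component of $\frac12[J,u]$. Thus the quadratic part of $I_{n,\gamma}$ is
$$\frac{(-1)^n}{2}\int\big([\gamma,J],(\ad\mu)^{-n}\partial^{n-1}J\big)
=\pm\sum_{\alpha>0,\ \alpha(\mu)\ne0}\frac{\alpha(\gamma)}{\alpha(\mu)^n}\int(e_\alpha,J)\,\partial^{n-1}(f_\alpha,J).$$
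This is nonzero for $0\neq\gamma\in\fz$. So the map in (i) is injective, hence bijective.
\end{proof}

\section{Proof of Theorem A.}

\subsection{The upper bound and commutativity.}\label{ss:upper}

In this subsection $\g$ is any simple Lie algebra. Fix $n\ge1$, and let $\mathcal F^j$ be the component of weight $n+1$ of
$$\VV_R(A^j)^{\fl[t]}\big/\,T\,\VV_R(A^j)^{\fl[t]}.$$
By Proposition~\ref{pr:Q}, $\mathcal F^0\to\mathcal F^1\to\mathcal F^2$ is a complex with an action of $\tau$. By Lemma~\ref{le:gauge}, its reduction modulo $\hbar$ is $F_{n+1}$. By Lemma~\ref{le:inj}, the operator $T$ is injective modulo $\hbar$ in the relevant weight, so each $\mathcal F^j$ is a free $R$-module of finite rank. Proposition~\ref{pr:Q}(iii) and the last assertion of Lemma~\ref{le:inj} give
$$\cI_n(\mu)=H^0(\mathcal F)\otimes_R\KK .$$

The submodule $H^0(\mathcal F)\subset\mathcal F^0$ is saturated. Hence its reduction embeds in $H^0(F)_{n+1}$, and Proposition~\ref{pr:classical}(i) gives
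\begin{equation}\label{eq:bound}
\dim\cI_n(\mu)\le\dim\fz,\qquad \sigma=(-1)^{n+1}\text{ on }\cI_n(\mu).
\end{equation}

Suppose that equality holds in \eqref{eq:bound}. Then every element of $H^0(F)_{n+1}$ lifts to $H^0(\mathcal F)$. The densities $(\gamma,h_n)$ are $\fl[t]$-invariant, by the uniqueness of $u$ in \eqref{eq:dress}. By Lemma~\ref{le:gauge}, restriction identifies $P^{\fl[t]}$ with $\bar P^\fl$, compatibly with $\partial$. So the lifts have classical limits $I_{n,\gamma}$ in $P/\partial P$. Thus part (i) of Theorem~A reduces to equality in \eqref{eq:bound}.

We now prove part (ii). The space $V^{\fl[t]}$ is the vertex subalgebra of $V$ whose fields commute with $\widehat\fl$. On $\VV(\g)$ the operators $a_{(0)}$ commute with $T$ and satisfy $(a_{(0)}b)_{(0)}=[a_{(0)},b_{(0)}]$. By the definition \eqref{eq:def}, this gives
$$[\cI_m(\mu),\cI_n(\mu)]\subset\cI_{m+n}(\mu).$$
Since $\sigma$ is an automorphism of $V$, it acts on the left-hand side by $(-1)^{m+1}(-1)^{n+1}=(-1)^{m+n}$. By \eqref{eq:bound} it acts on the right-hand side by $(-1)^{m+n+1}$. Therefore the bracket is zero.

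\subsection{Existence.}

Let $\g\ne\mathfrak{sl}_2$. Let $\mathcal G^0\xrightarrow{Q_0}\mathcal G^1\xrightarrow{Q_1}\mathcal G^2$ be the direct summand of $\mathcal F$ on which $\tau=(-1)^{n+1}$. Denote reductions modulo $\hbar$ by a bar. By Proposition~\ref{pr:classical}(ii), the reduced complex is exact in the middle term. Consequently
$$\operatorname{rk}\mathcal G^1=\operatorname{rk}\bar Q_0+\operatorname{rk}\bar Q_1\le\operatorname{rk}Q_0+\operatorname{rk}Q_1\le\operatorname{rk}\mathcal G^1,$$
where the last inequality uses $Q_1Q_0=0$. Hence $\operatorname{rk}Q_0=\operatorname{rk}\bar Q_0$. By Proposition~\ref{pr:classical}(i), the kernel of $\bar Q_0$ has dimension $\dim\fz$, and so the same is true of $Q_0$. This proves equality in \eqref{eq:bound}. For $\mathfrak{sl}_2$ the equality is proved in Section~\ref{ss:sl2}.

For part (iii), consider the $\CC[k]$-form $U(t^{-1}\g[t^{-1}])\otimes\CC[k]$ of $V$. On it $T$ does not depend on $k$, so its quotient by the image of $T$ is a graded free $\CC[k]$-module. The intersection of $\cI_n(\mu)$ with this module is a direct summand of rank $\dim\fz$. Its fibers at the points $k\in\CC$ are the required specializations. The commutation relations are polynomial identities in $k$, so they hold at every level. $\Box$

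\subsection{Relation to $\mathcal A_\mu$.}

Let $\mu$ be regular. A direct computation shows that the vectors \eqref{eq:quadratic} are $\h[t]$-invariant and that
$$(H_\gamma)_{(0)}v_\mu=2\sum_{\alpha>0}\alpha(\gamma)\big(e_\alpha[-1]v_{f_\alpha}-f_\alpha[-1]v_{e_\alpha}\big)=2\hbar^{-1}Tv_\gamma .$$
By \eqref{eq:bound}, their classes therefore span $\cI_1(\mu)$.

The action of zero modes on the circle in degree $0$ is given by Zhu's map $o:V\to U(\g)\otimes\KK$, written in the logarithmic coordinate \cite{Zh,FZ}. It satisfies $o(\vac)=1$, $o(Ta)=0$ and $o(a_{(0)}b)=[o(a),o(b)]$. Moreover, there are universal rational constants $b_{rj}$ such that
\begin{equation}\label{eq:zhu}
o(x[-r-1]a)=\delta_{r0}\,x\,o(a)+\sum_{j\ge0}b_{rj}\,o(x[j]a),\qquad r\ge0 .
\end{equation}

\begin{cor}\label{cor:finite}
For regular $\mu$, the spaces $o(\cI_n(\mu))$, $n\ge1$, together with $\h$, generate $\mathcal A_\mu\otimes\KK$.
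\end{cor}

\begin{proof}
We use three known facts. The algebra $\mathcal A_\mu$ depends algebraically on regular $\mu$, and $\operatorname{gr}\mathcal A_\mu=A_\mu$ \cite{R2,FFT}. It contains $\h$ and the elements $\sum_{\alpha>0}\frac{\alpha(\gamma)}{\alpha(\mu)}e_\alpha f_\alpha$ \cite{FFT}. For $\mu$ outside a countable union of proper closed subsets, $A_\mu$ is the Poisson centralizer of the symbols of these elements and of $\h$ \cite{R1}. For such $\mu$, it follows that $\mathcal A_\mu$ is their centralizer in $U(\g)$.

By \eqref{eq:zhu}, the elements $o(H_\gamma)$ agree with twice the above quadratic elements modulo $U(\h)\otimes\KK$. So Theorem~A(ii) gives $o(\cI_n(\mu))\subset\mathcal A_\mu\otimes\KK$ for such $\mu$. The space $\cI_n(\mu)$ is the kernel of a matrix which is linear in $\mu$ and has the same rank for all regular $\mu$. Hence the inclusion extends to all regular $\mu$.

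Formula \eqref{eq:zhu} also shows that $o(\cI_n(\mu))$ has PBW degree at most $n+1$. It shows further that, modulo $\hbar$, the map $o$ is the evaluation $P\to S(\g)$ at constant $J$. For constant $J$, the coefficients of $\Phi(J+\zeta\mu)$ are polynomials in the components of the $h_n$, $n\ge0$. These components are homogeneous of degree $n+1$ in $J$.

Now fix $m$ and consider monomials of total weight at most $m$ in $\hbar\h$ and in the images of the lifts of the $I_{n,\gamma}$. They lie in the part of $\mathcal A_\mu\otimes\KK$ of PBW degree at most $m$. Their reductions span a space containing the part of $A_\mu$ of degree at most $m$. Since $\operatorname{gr}\mathcal A_\mu=A_\mu$, a comparison of dimensions completes the proof.
\end{proof}

\section{Proof of Theorem B.}

Here $\g$ has rank at least $2$, so Theorem~A is available for $\g$. For $\g'$ we use only the upper bound \eqref{eq:bound}.

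Let $\fl'$ be the centralizer of $\mu_1$ in $\g'$, and let $\fz'$ be its center. For small $\varepsilon\ne0$, the centralizer of $\mu_0+\varepsilon\mu_1$ is $\fl=\fz_0\oplus\fl'$. Its center is $\fz_0\oplus\fz'$. We write $Q_y=\hbar^{-1}\Res_z\psi_y(z)$, so that $Q_{\mu_0+\varepsilon\mu_1}=Q_{\mu_0}+\varepsilon Q_{\mu_1}$.

\subsection{Functionals killed by $Q_{\mu_0}$.}

Let $V_0\subset V$ be the vertex algebra of $\fl_0$.

\begin{lemma}\label{le:kernel}
In degree $n+1$, the kernel of $Q_{\mu_0}:V/TV\to\VV(\g)/T\,\VV(\g)$ is the direct sum of $\cI_n(\mu_0)$ and $(V_0/TV_0)_{n+1}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{le:ss} we can write
$$V=\bigoplus_\lambda W_\lambda\otimes M_\lambda,\qquad\VV(\g)=\bigoplus_\lambda W_\lambda\otimes N_\lambda .$$
Here the $W_\lambda$ are irreducible Weyl modules of $\widehat\fl_0$, with $W_0=V_0$ and $M_0=V^{\fl_0[t]}$. We have $T=T_0\otimes1+1\otimes T_1$, where $T_0$ is the Sugawara operator of $\fl_0$. Also $Q_{\mu_0}=1\otimes\delta$, where $\delta:M_\lambda\to N_\lambda$ commutes with $T_1$.

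By Lemma~\ref{le:gauge} and Proposition~\ref{pr:classical}(iii), applied to $\mu_0$, the only $\fl_0$-singular vectors of $V$ killed by $Q_{\mu_0}$ are the multiples of $\vac$. Thus $\ker\delta=\KK\vac\subset M_0$.

The proof of Lemma~\ref{le:inj} applies to $\fl_0$ as well. It shows that $T_0$ is injective on $W_\lambda$ for $\lambda\ne0$, and on the positive degree part of $W_0$. These spaces are therefore free graded $\KK[T_0]$-modules. Let $S_\lambda$ be spaces of free generators. Then
$$V/TV=M_0/T_1M_0\ \oplus\ \bigoplus_\lambda S_\lambda\otimes M_\lambda ,$$
and there is the same decomposition for $\VV(\g)$, with $N_\lambda$ in place of $M_\lambda$. The operator $Q_{\mu_0}$ respects these decompositions. On the first summand its kernel in degree $n+1$ is $\cI_n(\mu_0)$. On the remaining ones it acts as $1\otimes\delta$, with kernel $S_0\otimes\vac$. This is the positive degree part of $V_0/TV_0$.
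\end{proof}

\subsection{The limit.}

The spaces $\cI_n(\mu_0+\varepsilon\mu_1)$ depend rationally on $\varepsilon$. So their limit exists, and it has dimension $\dim\fz_0+\dim\fz'$. Let $I(\varepsilon)$ be a section which is regular at $\varepsilon=0$, and put $I=I(0)$. Then $I=\int a$ for some $a\in V^{\fl[t]}$, and $Q_{\mu_0}I=0$. By Lemma~\ref{le:kernel},
$$I=I''+I',\qquad I''\in\cI_n(\mu_0),\quad I'\in V_0/TV_0 .$$
We claim that $I'\in\cI'_n(\mu_1)$.

Let $p:V\to V_0$ be the projection which kills the positive degree parts of all $M_\lambda$. It commutes with $\widehat\fl_0$ and with $T$, and it kills $I''$. Hence $I'=\int a'$, where $a'=p(a)$ lies in $V_0^{\fl[t]}=(V')^{\fl'[t]}$.

Let $\VV'\subset\VV(\g)$ be the $\widehat{\g'}$-submodule generated by the vectors $v_y$ with $y\in\g'$. It is the Weyl module of $\widehat{\g'}$ on the adjoint representation. Let $T'$ be its Sugawara operator. By Lemma~\ref{le:ss}, there is a graded $\widehat{\g'}$-linear projection $p':\VV(\g)\to\VV'$ which is the orthogonal projection $\g\to\g'$ in degree $0$. It kills all $\g'$-singular vectors of positive degree. The difference between $T$ and the Sugawara operator of $\g'$ commutes with $\widehat{\g'}$ and raises the degree. Hence $p'T=T'p'$.

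We have $p'Q_{\mu_0}=0$ on $V$. Indeed, this map is $\widehat{\g'}$-linear and lowers the degree by $1$. So it is enough to evaluate it on $\g'$-singular vectors of degree $1$. On $x[-1]\vac$ its value is proportional to the projection of $[\mu_0,x]$ to $\g'$, which is zero.

Now apply $p'$ to the equation $(Q_{\mu_0}+\varepsilon Q_{\mu_1})I(\varepsilon)=0$, divide by $\varepsilon$, and set $\varepsilon=0$. By Proposition~\ref{pr:Q}(iii), we obtain
$$p'\big((a'+a'')_{(0)}v_{\mu_1}\big)\in T'\,\VV',$$
where $a''\in V^{\fl_0[t]}$ represents $I''$. The operator $a''_{(0)}$ commutes with $\widehat{\g'}$. So $a''_{(0)}v_{\mu_1}$ is a $\g'$-singular vector of degree $n\ge1$, and $p'$ kills it. The vector $a'_{(0)}v_{\mu_1}$ already lies in $\VV'$. Therefore $a'_{(0)}v_{\mu_1}\in T'\,\VV'$, which proves the claim.

We have shown that
\begin{equation}\label{eq:incl}
\lim_{\varepsilon\to0}\cI_n(\mu_0+\varepsilon\mu_1)\subset\cI_n(\mu_0)\oplus\cI'_n(\mu_1).
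\end{equation}
By \eqref{eq:bound}, the right-hand side has dimension at most $\dim\fz_0+\dim\fz'$. This is the dimension of the left-hand side, so the two spaces coincide. $\Box$

\subsection{The case of $\mathfrak{sl}_2$.}\label{ss:sl2}

Apply the above to $\g=\mathfrak{sl}_3$ and $\g'=\mathfrak{sl}_2$. The left-hand side of \eqref{eq:incl} has dimension $2$, and $\cI_n(\mu_0)$ has dimension $1$. Hence $\cI'_n(\mu_1)\ne0$, so equality holds in \eqref{eq:bound} for $\mathfrak{sl}_2$. By Section~\ref{ss:upper}, this completes the proof of Theorem~A. $\Box$

\subsection{Open questions.}

Our results concern the local Hamiltonians. Feigin and Frenkel \cite{FF3} also predict non-local Hamiltonians commuting with them, and a description of the joint spectrum by affine opers. Neither is proved here.

In the Gelfand-Tsetlin limit of types B and C, it is natural to look for an indexing of the eigenvectors by affine versions of the patterns in \cite{RZ}. For the use of affine patterns in type A, see \cite{BMRT}.

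Finally, the complex of Section~2 suggests an approach to the higher Hamiltonians of affine Gaudin models with several marked points, conjectured in \cite{LVY}. There $\mu$ is replaced by a dynamical current, which need not be semisimple. Lemma~\ref{le:B} then fails, and a substitute for it would be needed.

\end{document}
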